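# Robust Estimation of Ising Models with Arbitrary External Fields up to the Spectral Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of an Ising model on $M$ binary variables when an $\epsilon$ fraction of the data is arbitrary. Polynomial-time estimators with an error free of $M$ were known under Dobrushin's condition, and only for a zero or small external field. We remove the restriction on the field, and we also cover every interaction matrix whose eigenvalues lie in an interval of length $\gamma<1$. The total variation error is $O(\epsilon\log^6(1/\epsilon))$. In the spectral case it improves to $O(\epsilon\log(1/\epsilon))$ when the marginal probabilities are balanced. The estimator expands the model to first order around a pilot fit in Bahadur coordinates, so that the pilot error $\sqrt\epsilon$ enters only through its square. The threshold is sharp. For every $\gamma>1$, no polynomial-time estimator that returns an Ising model has a vanishing dimension-free error unless $\mathrm{NP}=\mathrm{RP}$, even for models that are easy to estimate from clean data.

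## 1. Introduction

The Ising model is a standard description of dependent binary outcomes such as purchases, diagnoses and neural spikes. Data of this kind often contain rare outcomes, and they often contain records that do not follow the model. In high dimensions, a small fraction of such records can move the maximum likelihood fit to total variation distance almost one from the truth. Minimum distance estimators keep the error at $O(\epsilon)$, but the known implementations take exponential time. For which Ising models can a dimension-free error be achieved in polynomial time?

Diakonikolas, Kane, Stewart and Sun (2021) gave the first answer. They achieve error $O(\epsilon\log(1/\epsilon))$ under Dobrushin's condition with zero external field. They allow a nonzero field only if both the field and the interactions are sufficiently small. Arbitrary fields are difficult even without interactions, where nearly optimal error was obtained only recently (Arulandu et al. 2025). With clean data, by contrast, efficient estimation is possible throughout the spectral regime $\lambda_{\max}(J)-\lambda_{\min}(J)<1$ (Anari et al. 2024, Daskalakis et al. 2025). To our knowledge, robust estimation has remained open both for general fields and in this regime.

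Two obstacles arise. The unknown marginal probabilities set the scale on which every correlation must be measured, and rare outcomes make the standardized statistics heavy tailed. In addition, detecting outliers accurately requires the covariance of those statistics, which depends nonlinearly on the unknown model.

We take our approach from Belloni, Chen and Harding (2024), who estimate sparse Bahadur coefficients from uncontaminated data. They treat the marginals as a nuisance, expand to first order around a pilot estimate, and optimize over a set that contains the true nuisance. The resulting program is tractable, and the pilot error contributes only at second order. This fits contamination well. A pilot with error $\sqrt\epsilon$ can be built from variance bounds alone, and a second-order remainder of size $\epsilon$ costs no more than the contamination already present.

**Contributions.** First, we give a polynomial-time estimator with error $O(\epsilon\log^6(1/\epsilon))$, for arbitrary fields, over any convex class of interactions with bounded operator norm and a uniform Poincaré inequality. This includes the spectral and Dobrushin regimes. Second, we prove dimension-free variance, projection and moment inequalities for quadratic functions that remain valid as the marginals approach zero or one. Third, we show that robust proper estimation is NP-hard beyond the spectral threshold.

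**Related Literature.** Prasad et al. (2020) study robust estimation of Ising models with exponential-time estimators. Diakonikolas, Kane and Sun (2022) give statistical query evidence that error $o(\epsilon\log(1/\epsilon))$ is intractable at high temperature. Our pilot uses the filter of Diakonikolas et al. (2016) and the resilience argument of Steinhardt et al. (2018). Testing the marginals with bounded vectors is close to the approach of Arulandu et al. (2025), and correcting a pilot in one step goes back to Le Cam.

Our inequalities extend product-measure results of Bourgain (1980) and Giné et al. (2000). The proofs use iterated functional inequalities, as in Adamczak et al. (2019), and the Hubbard–Stratonovich transform, as in Bauerschmidt and Bodineau (2019).

Galanis et al. (2024) prove hardness of sampling beyond the spectral threshold, and Risteski and Vuong (2026) establish a computational phase transition for learning to sample. Our lower bound concerns estimators that only have to return parameters. It combines phase gadgets (Sly 2010), secret sharing of circuits (Ishai et al. 2003) and a promise problem of Even et al. (1984).

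## 2. Problem Formulation

Let $\theta=(J,h)$, where $J$ is a symmetric $M\times M$ matrix with zero diagonal and $h\in\mathbb R^M$. The Ising model on $y\in\{0,1\}^M$ is
$$P_\theta(y)\propto\exp\big(\tfrac12x'Jx+h'x\big),\qquad x=2y-\mathbf 1 .$$
We observe independent draws from an arbitrary distribution $P_{\rm obs}$ that satisfies
$$\mathrm{TV}(P_{\rm obs},P_{\theta_0})\le\epsilon. \tag{1}$$
The bound $\epsilon$ is known, and $\theta_0=(J_0,h_0)$ is not. This is the contamination model of Diakonikolas et al. (2021). We seek $\hat\theta$ with $P_{\hat\theta}$ close to $P_{\theta_0}$.

### 2.1. Connection to the Bahadur Representation

Let $v(t)=t(1-t)$. For $\alpha\in(0,1)^M$, write $v_j=v(\alpha_j)$, $\bar y=y-\alpha$ and $z_j=\bar y_j/\sqrt{v_j}$. The vector
$$W(\alpha,y)=\big((z_j)_j,\ (z_iz_j)_{i<j}\big)$$
collects the first two orders of the basis of Bahadur (1961). A *quadratic* is a function, with values in a Euclidean space, of the form
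$$f(y)=c_0+\sum_jc_j\bar y_j+\sum_{i<j}c_{ij}\bar y_i\bar y_j ,$$
where we set $c_{ji}=c_{ij}$ and $c_{ii}=0$. We use two seminorms:
$$\|f\|_\alpha^2=\sum_jv_j|c_j|^2+\sum_{i<j}v_iv_j|c_{ij}|^2,$$
$$[f]_\alpha^2=\max\Big\{\|f\|_\alpha^2,\ \ \max_i\Big(|c_i|^2+\sum_jv_j|c_{ij}|^2\Big),\ \ \max_{i,j}|c_{ij}|^2\Big\}.$$
The first is the Euclidean norm of the coefficients of $f$ on $W(\alpha,\cdot)$. The second also limits the effect of one or two rare outcomes.

Recentering at $\tilde\alpha$ replaces $c_j$ by $c_j+\sum_lc_{jl}(\tilde\alpha_l-\alpha_l)$. Hence, if $v(\tilde\alpha_j)\le Kv_j$ for all $j$ and $\sum_j(\tilde\alpha_j-\alpha_j)^2/v_j\le K$, Cauchy–Schwarz gives
$$\|f\|_{\tilde\alpha}\le C_K\|f\|_\alpha,\qquad [f]_{\tilde\alpha}\le C_K[f]_\alpha. \tag{2}$$

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\operatorname{Var}F=\mathbb E|F-\mathbb EF|^2$, $y^S=\prod_{j\in S}y_j$ and $\alpha^S=\prod_{j\in S}\alpha_j$. The discrete derivative is $\partial_jF=F|_{y_j=1}-F|_{y_j=0}$, and $\partial_S=\prod_{j\in S}\partial_j$. The constant $C$ and the constants in $\lesssim$ and $\asymp$ depend only on $\lambda$ and $\kappa$ below, unless stated otherwise. In the upper bounds, $\epsilon$ is smaller than such a constant.

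## 3. Technical Assumptions

**Assumption 1 (Interactions).** The matrix $J_0$ belongs to a known compact convex set $\mathcal J$, and $\|J\|_{\rm op}\le\lambda$ on $\mathcal J$. A point of $\mathcal J$ within inverse-polynomial distance of the projection onto $\mathcal J$ can be computed in polynomial time.

**Assumption 2 (Poincaré inequality).** For all $J\in\mathcal J$, all $h$ and all functions $F$, under $P_{(J,h)}$,
$$\operatorname{Var}F\le\kappa\sum_j\mathbb E\operatorname{Var}(F\mid Y_{-j}). \tag{3}$$

Neither assumption restricts $h_0$ or requires knowledge of the graph.

**Example 1 (Spectral condition).** Let $\mathcal J=\{J:\lambda_{\max}(J)-\lambda_{\min}(J)\le\gamma\}$ with $\gamma<1$. Eldan et al. (2022) prove (3) with $\kappa=1/(1-\gamma)$ for every field. With high probability, this class contains the Sherrington–Kirkpatrick matrix $J_{ij}\sim\mathcal N(0,\beta^2/M)$ when $4\beta<\gamma$. The absolute row sums of that matrix are of order $\sqrt M$, so it is far outside Dobrushin's regime. ∎

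**Example 2 (Dobrushin's condition).** Let $\mathcal J=\{J:\max_i\sum_j|J_{ij}|\le\gamma\}$ with $\gamma<1$. Then (3) holds with $\kappa=1/(1-\gamma)$ for every field (Wu 2006). ∎

## 4. Proposed Estimators

We first define a *plug-in estimator*, which serves as the pilot, and then the *first-order estimator*. We use three independent batches of $N$ observations. The constants $K_1,\dots,K_5$ are sufficiently large and are chosen in that order.

For weights $w$ on a batch, $\mathbb E_w$ denotes the normalized weighted average. Weights start at $1/N$. To *filter with* a function $F$ is to multiply $w_i$ by $1-\tau_i/\tau_{\max}$, where $\tau_i=|F(Y_i)-\mathbb E_wF|^2$ and the maximum is over points of positive weight.

The first batch gives the marginals. Write $a=\mathbb E_wY$. As long as some $X\succeq0$ with all $X_{jj}\le1$ satisfies
$$\langle X,\operatorname{Cov}_wY\rangle>K_1\Big(\epsilon+\sum_jX_{jj}v(a_j)\Big), \tag{4}$$
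we filter with $X^{1/2}y$. We then let $\hat\alpha_j$ be $a_j$ truncated to $[\epsilon/M,1-\epsilon/M]$. From now on, $\hat v_j=v(\hat\alpha_j)$ and $W=W(\hat\alpha,\cdot)$.

The second batch gives the correlations. As long as some unit vector $u$ has $\operatorname{Var}_w(u'W)>K_2$, we filter with $u'W$. Let $\hat r$ be the final $\mathbb E_wW$ with its $M$ first-order coordinates set to zero. We can write $\log P_\theta=t(\theta)'W-\Lambda(\theta)$, where $t$ is linear and $\Lambda$ is convex. The plug-in estimator $\hat\theta^{\rm PI}$ maximizes
$$\ell(\theta)=t(\theta)'\hat r-\Lambda(\theta)\quad\text{over}\quad\Theta=\mathcal J\times[-B,B]^M,\qquad B=K_3(M+\log(1/\epsilon)), \tag{5}$$
to within $(\epsilon/M)^3$. We write $Q=P_{\hat\theta^{\rm PI}}$.

These filters only compare variances up to a constant factor, so they guarantee only an error of order $\sqrt\epsilon$. A sharper method would match the reweighted data to the means and variances of a candidate $P_\theta$, but that problem is not convex in $\theta$. We therefore replace $P_\theta$ by its first-order expansion $(1+g_\theta)Q$, where
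$$g_\theta=\big(t(\theta)-t(\hat\theta^{\rm PI})\big)'(W-\mathbb E_QW),\qquad \mathbb E^{\rm FO}_\theta F=\mathbb E_Q[(1+g_\theta)F].$$

The remaining nuisance is the set of clean observations. On the third batch we represent it by an element of
$$\mathcal A=\Big\{w\ge0:\ \sum_iw_i=1,\ \ w_i\le\frac1{(1-K_4\epsilon)N}\Big\}.$$
Let $\mathcal F$ be the set of quadratics with $\mathbb E_Qf=0$ and $[f]_{\hat\alpha}\le1$, and let $\mathcal F_1$ be its real-valued members. With $L=K_5\log^3(1/\epsilon)$, define
$$\Psi(\theta,w)=\mathrm{KL}(Q\|P_\theta)+\mathbb E_Qg_\theta^2+\sup_{f\in\mathcal F_1}(\mathbb E_w-\mathbb E_\theta^{\rm FO})f+\frac1L\sup_{f\in\mathcal F}(\mathbb E_w-\mathbb E^{\rm FO}_\theta)|f|^2. \tag{6}$$
The first-order estimator $\hat\theta^{\rm FO}$ is obtained by minimizing $\Psi$ over $\Theta\times\mathcal A$ to within $\epsilon$.

All four terms of (6) are nonnegative and jointly convex. The first two keep $\theta$ where the expansion is accurate. In the last two, an adversary chooses a test function. This differs from Belloni et al. (2024), where the adversary chooses the nuisance. Allowing vector-valued $f$ makes the last supremum a semidefinite program.

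## 5. Theoretical Results

### 5.1. Rates of Convergence below the Threshold

In this subsection, Assumptions 1 and 2 hold and $N=\lceil(M/\epsilon)^{C}\rceil$ for a sufficiently large $C$.

**Proposition 1 (Plug-in estimator).** *With probability at least $0.99$, there is $\theta_*\in\Theta$ such that*
$$\mathrm{TV}(P_{\theta_*},P_{\theta_0})+\mathrm{KL}(Q\|P_{\theta_*})+\mathbb E_Qg_{\theta_*}^2\le C\epsilon, \tag{7}$$
*and the marginals $\alpha^Q$ of $Q$ satisfy $[\,\cdot\,]_{\alpha^Q}\asymp[\,\cdot\,]_{\hat\alpha}$. In particular, $\mathrm{TV}(Q,P_{\theta_0})\le C\sqrt\epsilon$.*

The auxiliary $\theta_*$ is needed because contamination can erase a rare outcome entirely, so $h_0$ itself cannot be estimated.

**Theorem 1 (First-order estimator).** *The estimator $\hat\theta^{\rm FO}$ can be computed in randomized time polynomial in $M/\epsilon$. With probability at least $0.95$,*
$$\mathrm{TV}(P_{\hat\theta^{\rm FO}},P_{\theta_0})\le C\epsilon\log^6(1/\epsilon).$$

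An error of order $\epsilon$ is unavoidable under (1), so the rate is optimal up to the logarithmic factor. Balanced marginals reduce that factor.

**Corollary 1.** *In Example 1, suppose that all marginals of $P_{\theta_0}$ lie in $[c,1-c]$, as they do when $h_0=0$. With $L=K_5\log(1/\epsilon)$, the error is at most $C\epsilon\log(1/\epsilon)$, where the constants depend only on $\gamma$ and $c$.*

**Table 1.** Polynomial-time estimators under contamination.

| Estimator | Interactions | External field | Error |
|---|---|---|---|
| Diakonikolas et al. (2021) | Dobrushin | zero | $\epsilon\log(1/\epsilon)$ |
| Diakonikolas et al. (2021) | small row sums | small | $\epsilon\log(1/\epsilon)$ |
| Arulandu et al. (2025) | none | arbitrary | $\tilde O(\epsilon)$ |
| Plug-in | spectral or Dobrushin | arbitrary | $\sqrt\epsilon$ |
| First-order | spectral or Dobrushin | arbitrary | $\epsilon\log^6(1/\epsilon)$ |
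| First-order | spectral | balanced marginals | $\epsilon\log(1/\epsilon)$ |

### 5.2. Hardness above the Threshold

**Theorem 2.** *There is an absolute constant $\delta_0>0$ with the following property. Fix $\gamma>1$ and $\epsilon>0$, and consider the models with*
$$\lambda_{\max}(J_0)-\lambda_{\min}(J_0)\le\gamma,\qquad\max_i\sum_j|J_{0,ij}|\le\gamma,\qquad\|h_0\|_\infty\le1. \tag{8}$$
*Suppose that a randomized polynomial-time algorithm, given samples satisfying (1), returns with probability $2/3$ the rational parameters of some Ising model within total variation $\delta_0$ of $P_{\theta_0}$. Then $\mathrm{NP}=\mathrm{RP}$.*

The models in (8) have bounded width, so they can be estimated in polynomial time from clean data (Klivans and Meka 2017). For these models, contamination is therefore the cause of the hardness.

## 6. Discussion

Theorems 1 and 2 locate the computational threshold for robust proper estimation at $\gamma=1$. They leave the critical value open, and Theorem 2 does not address estimators that return other kinds of distributions. We have not optimized the power of the logarithm or the sample size. On the subclass they treat, Diakonikolas et al. (2021) need only $\tilde O(M^2/\epsilon^2)$ observations. It would also be useful to remove the convexity of $\mathcal J$.

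## Appendix

The lemmas cited here are proved in the Electronic Companion.

**Proof of Theorem 1.** The running time is treated in Section EC.3. We condition on the event of Proposition 1 and write $g_*=g_{\theta_*}$ and $\mathbb E^{\rm FO}_*=\mathbb E^{\rm FO}_{\theta_*}$.

*Step 1: the remainder.* Let $u=\log(P_\theta/Q)$, so that $u=g_\theta-\mathrm{KL}(Q\|P_\theta)$. The function $e^u-1-u$ is nonnegative, and its mean under $Q$ is $\mathrm{KL}(Q\|P_\theta)$. Therefore
$$\|P_\theta-(1+g_\theta)Q\|_1\le2\,\mathrm{KL}(Q\|P_\theta). \tag{9}$$
Let $P^\circ$ be the normalization of $\min(P_{\theta_*},2Q)$. Since $(e^u-2)_+\le2(e^u-1-u)$, this truncation removes mass $O(\epsilon)$ by (7). Hence
$$P^\circ\le3Q,\qquad\mathrm{TV}(P^\circ,P_{\rm obs})\lesssim\epsilon,\qquad\|P^\circ-(1+g_*)Q\|_1\lesssim\epsilon. \tag{10}$$

*Step 2: tails.* Lemma 5 with $m=\lceil\log(1/\epsilon)\rceil$ gives $\mathbb E_Q|f|^{2m}\le(L/e)^{2m}$ for $f\in\mathcal F$. Thus $\mathbb E_Q[|f|^4;|f|>L]\le L^4\epsilon^2$. Splitting at $|f|=L$ and applying Cauchy–Schwarz, we obtain
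$$\mathbb E_Q\big[|\psi||f|^k\big]\lesssim L^k\big(\epsilon+\mathbb E_Q|\psi|\big)\qquad\text{for }k=1,2,\text{ whenever }\mathbb E_Q\psi^2\lesssim1. \tag{11}$$

*Step 3: the sample.* By (10), we can couple the third batch with an i.i.d. sample from $P^\circ$ so that, with high probability, they differ in at most $K_4\epsilon N$ points. Let $\nu$ be the empirical law of that sample.

The vector $W$ has polynomial dimension and is bounded by a polynomial in $M/\epsilon$. We apply Hoeffding's inequality to the entries of $W$ and $WW'$, and to $(f^2-L^2)_+$ over a net of $\mathcal F_1$. With high probability, the expectations under $\nu$ and $P^\circ$ then differ by at most $\epsilon$ for all $|f|^2$ with $f\in\mathcal F$, and for all $f$ and $(f^2-L^2)_+$ with $f\in\mathcal F_1$. By (10) and (11),
$$\sup_{\mathcal F_1}|(\mathbb E_\nu-\mathbb E_*^{\rm FO})f|\lesssim\epsilon L,\qquad\sup_{\mathcal F}\big|(\mathbb E_\nu-\mathbb E^{\rm FO}_*)|f|^2\big|\lesssim\epsilon L^2. \tag{12}$$
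Step 2 and $P^\circ\le3Q$ also give $\mathbb E_\nu(f^2-L^2)_+\lesssim\epsilon L^2$. So every measure $\mu\le\nu$ of mass $O(\epsilon)$ satisfies
$$\int f^2\,d\mu\lesssim\epsilon L^2,\qquad\int|f|\,d\mu\lesssim\epsilon L\qquad(f\in\mathcal F_1). \tag{13}$$

*Step 4: the objective at the truth.* Let $w_*\in\mathcal A$ be uniform on the points where the two samples agree. By (13), $|(\mathbb E_{w_*}-\mathbb E_\nu)f|\lesssim\epsilon L$ on $\mathcal F_1$. On $\mathcal F$ we have $\mathbb E_{w_*}|f|^2\le\mathbb E_\nu|f|^2/(1-K_4\epsilon)$ and $\mathbb E_\nu|f|^2\lesssim1$. With (7) and (12), this gives $\Psi(\theta_*,w_*)\lesssim\epsilon L$. The computed solution $(\hat\theta,\hat w)$ therefore satisfies
$$\Psi(\hat\theta,\hat w)\lesssim\epsilon L. \tag{14}$$

*Step 5: identification.* Let $\rho=\mathbb E_Q|g_{\hat\theta}-g_*|$. We project $\operatorname{sign}(g_{\hat\theta}-g_*)$ onto the quadratics in $L^2(Q)$ and center the projection. By Lemma 4, dividing by a constant gives an $f\in\mathcal F_1$. Since $g_{\hat\theta}-g_*$ is a centered quadratic, (12) and (14) yield
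$$\rho=C(\mathbb E^{\rm FO}_{\hat\theta}-\mathbb E^{\rm FO}_*)f\lesssim|(\mathbb E_{\hat w}-\mathbb E_\nu)f|+\epsilon L.$$
Write $\hat w-\nu=\mu_+-\mu_-$, where $\mu_\pm$ have mass at most $2K_4\epsilon$ and $\mu_-\le\nu$. By (12)–(14), and then by (11) with $\psi=g_{\hat\theta}-g_*$,
$$\int f^2\,d\mu_+\le\mathbb E_Q[(g_{\hat\theta}-g_*)f^2]+C\epsilon L^2\lesssim L^2(\epsilon+\rho). \tag{15}$$
We use Cauchy–Schwarz for $\mu_+$ and (13) for $\mu_-$. This gives $\rho\lesssim L\sqrt{\epsilon(\epsilon+\rho)}+\epsilon L$, and hence $\rho\lesssim\epsilon L^2$. Finally, (7), (9) and (14) give
$$\mathrm{TV}(P_{\hat\theta},P_{\theta_0})\lesssim\rho+\epsilon L\lesssim\epsilon\log^6(1/\epsilon).\qquad∎$$

**Proof of Corollary 1.** By the proof of Proposition 1, both $\hat\alpha$ and $\alpha^Q$ lie in $[c/2,1-c/2]^M$ for small $\epsilon$. A real quadratic $f$ with $\|f\|_{\hat\alpha}\le1$ therefore has coefficients $(c_j,c_{ij})$ of Euclidean norm $O(1)$.

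For $|t|$ below a constant, the law $Q_t\propto e^{tf}Q$ satisfies the spectral condition with $(1+\gamma)/2$. Let $\alpha_t$ be its marginals. Lemma 3 gives $(\operatorname{Var}_tf)^{1/2}\lesssim1+|\alpha_t-\alpha^Q|$, and Lemma 1(a) gives $|\dot\alpha_t|\lesssim(\operatorname{Var}_tf)^{1/2}$. By Grönwall's inequality, $\operatorname{Var}_tf\lesssim1$. Hence $\log\mathbb E_Qe^{t(f-\mathbb E_Qf)}\lesssim t^2$.

It follows that centered real quadratics satisfy $\|f\|_{L^{2m}(Q)}\lesssim m\|f\|_{\hat\alpha}$. Minkowski's inequality for $|f|^2$ extends this bound to vector values. So Step 2 holds with $L=K_5\log(1/\epsilon)$.

By the same bound, Lemma 3 and Hölder's inequality, the $L^1$, $L^2$ and $L^4$ norms of centered quadratics are equivalent. Thus $\mathbb E_Q[(g_{\hat\theta}-g_*)f^2]\lesssim\rho$ in (15). Step 5 now gives $\rho\lesssim\sqrt{\epsilon(\epsilon L^2+\rho)}+\epsilon L$, so $\rho\lesssim\epsilon L$. ∎

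## References

- Adamczak R, Kotowski M, Polaczyk B, Strzelecki M (2019) A note on concentration for polynomials in the Ising model. *Electron. J. Probab.*
- Anari N, Jain V, Koehler F, Pham HT, Vuong TD (2024) Universality of spectral independence with applications to fast mixing in spin glasses. *SODA*.
- Arulandu A, Diakonikolas I, Kane D, Li J (2025) Agnostic product mixed state tomography via robust statistics. arXiv:2510.08472.
- Bahadur RR (1961) A representation of the joint distribution of responses to $n$ dichotomous items. *Studies in Item Analysis and Prediction*.
- Bauerschmidt R, Bodineau T (2019) A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.*
- Belloni A, Chen Y, Harding M (2024) Adversarial estimation of binary configuration probabilities under sparse dependence. arXiv:2410.15166.
- Bourgain J (1980) Walsh subspaces of $L^p$-product spaces. *Séminaire d'Analyse Fonctionnelle*.
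- Daskalakis C, Kandiros V, Yao R (2025) Estimating Ising models in total variation distance. arXiv:2511.21008.
- Diakonikolas I, Kamath G, Kane D, Li J, Moitra A, Stewart A (2016) Robust estimators in high dimensions without the computational intractability. *FOCS*.
- Diakonikolas I, Kane D, Stewart A, Sun Y (2021) Outlier-robust learning of Ising models under Dobrushin's condition. *COLT*.
- Diakonikolas I, Kane D, Sun Y (2022) Optimal SQ lower bounds for robustly learning discrete product distributions and Ising models. *COLT*.
- Eldan R, Koehler F, Zeitouni O (2022) A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields*.
- Even S, Selman A, Yacobi Y (1984) The complexity of promise problems with applications to public-key cryptography. *Inform. Control*.
- Galanis A, Kalavasis A, Kandiros AV (2024) On sampling from Ising models with spectral constraints. *RANDOM*.
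- Giné E, Latała R, Zinn J (2000) Exponential and moment inequalities for U-statistics. *High Dimensional Probability II*.
- Ishai Y, Sahai A, Wagner D (2003) Private circuits: securing hardware against probing attacks. *CRYPTO*.
- Klivans A, Meka R (2017) Learning graphical models using multiplicative weights. *FOCS*.
- O'Donnell R (2014) *Analysis of Boolean Functions*. Cambridge University Press.
- Prasad A, Srinivasan V, Balakrishnan S, Ravikumar P (2020) On learning Ising models under Huber's contamination model. *NeurIPS*.
- Risteski A, Vuong TD (2026) A computational phase transition for learning-to-sample from Ising models. arXiv:2605.24752.
- Sly A (2010) Computational transition at the uniqueness threshold. *FOCS*.
- Steinhardt J, Charikar M, Valiant G (2018) Resilience: a criterion for learning in the presence of arbitrary outliers. *ITCS*.
- Wu L (2006) Poincaré and transportation inequalities for Gibbs measures under the Dobrushin uniqueness condition. *Ann. Probab.*

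# Electronic Companion

## EC.1. Technical Lemmas for Section 5.1

Call an Ising model *regular* if $\|J\|_{\rm op}\le\lambda$ and (3) holds for this $J$ and every field. Regularity is preserved by relabeling $y_j\mapsto1-y_j$. It is also preserved by conditioning on coordinates, as one sees by sending their fields to infinity. Summing over coordinates extends (3) to vector-valued $F$.

In Lemmas 1–5, $P$ is regular with marginals $\alpha$. The seminorms are invariant under relabeling, so we assume $\alpha_j\le1/2$, which gives $v_j\le\alpha_j\le2v_j$. We write $\mathbb E^S$ for expectation conditional on $Y^S=1$, and set $b=2h+2J(2\alpha-\mathbf 1)$. Then
$$P(y)\propto\exp(2\bar y'J\bar y+b'y).$$

**Lemma 1.**

(a) $\operatorname{Cov}Y\preceq\kappa\operatorname{diag}(v_j)$.

(b) $|b_j-\operatorname{logit}\alpha_j|\le C$.

(c) $P(Y^S=1)\le C^{|S|}\alpha^S$. *If $G$ does not depend on the coordinates in $S$, then* $|\mathbb E^SG|^2\le C^{|S|}\mathbb E|G|^2$.

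*Proof.* Part (a) is (3) for linear functions. It holds under every field, and the Hessian of the log moment generating function is such a covariance. So $\log\mathbb Ee^{u'\bar Y}\le\kappa|u|^2/8$.

Let $R=4\sum_{j\in S}|(J\bar Y)_j|+2\lambda|S|$. Summing the last bound over the $2^{|S|}$ choices of signs gives $\mathbb Ee^{4R}\le C^{|S|}$. Changing the coordinates of $Y$ in $S$ changes $2\bar Y'J\bar Y$ by at most $R$. The conditional law of those coordinates given the others is therefore within a factor $e^{\pm2R}$ of the product law with logits $b_j$. Taking $S=\{j\}$ and averaging proves (b).

For general $S$, let $\pi_S=P(Y^S=1\mid Y_{-S})$. The same comparison gives $\mathbb E\pi_S^2\le C^{|S|}(\alpha^S)^2$, and Jensen's inequality gives $\mathbb E\pi_S\ge C^{-|S|}\alpha^S$. Since $\mathbb E^SG=\mathbb E[\pi_SG]/\mathbb E\pi_S$, part (c) follows from Cauchy–Schwarz. ∎

**Lemma 2.** *For every $F$,*
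$$\operatorname{Var}F\le\sum_{S\ne\emptyset}C^{|S|}\,|S|!\,\alpha^S\,\mathbb E|\partial_SF|^2.$$

*Proof.* Let $e_S=\mathbb E[Y^S|\partial_SF|^2]$. Since $\mathbb E\operatorname{Var}(F\mid Y_{-j})\le e_{\{j\}}$, we have $\operatorname{Var}F\le\kappa\sum_je_{\{j\}}$. We apply this inequality to $\partial_SF$ conditional on $Y^S=1$ and multiply by $P(Y^S=1)$. Lemma 1(c) bounds the squared mean, so
$$e_S\le C^{|S|}\alpha^S\,\mathbb E|\partial_SF|^2+\kappa\sum_{j\notin S}e_{S\cup\{j\}}.$$
When this recursion is iterated, each $S$ is reached in $|S|!$ orders. ∎

**Lemma 3.** *For every quadratic $f$, $\operatorname{Var}f\asymp\|f\|_\alpha^2$.*

*Proof.* Lemma 1(a) gives $\mathbb E|\partial_jf|^2\le|c_j|^2+\kappa\sum_lv_l|c_{jl}|^2$. The upper bound follows from Lemma 2.

For the lower bound, let $A=4(J+\lambda I)\succeq0$ and $Z=A^{1/2}\bar Y+\xi$, where $\xi$ is an independent standard Gaussian vector. Given $Z$, the coordinates of $Y$ are independent, with logits $b_j-2\lambda(1-2\alpha_j)+U_j$ where $U=A^{1/2}Z$. By Lemma 1, $\mathbb EU_j^2\le C$, and the conditional variances satisfy $v_j(Z)\gtrsim v_je^{-|U_j|}$.

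The Bahadur basis of the conditional product law is orthonormal. Together with Jensen's inequality, this gives
$$\operatorname{Var}f\ge\mathbb E\operatorname{Var}(f\mid Z)\ge\sum_{i<j}|c_{ij}|^2\,\mathbb E[v_i(Z)v_j(Z)]\gtrsim\sum_{i<j}v_iv_j|c_{ij}|^2.$$
The same argument gives $\operatorname{Var}(\sum_jc_j\bar Y_j)\gtrsim\sum_jv_j|c_j|^2$. By the upper bound and the display, the second-order part of $f$ has variance $\lesssim\operatorname{Var}f$. By the triangle inequality, so does its first-order part. ∎

**Lemma 4.** *Let $|\varphi|\le1$, and let $f$ be its $L^2(P)$ projection onto the real quadratics or onto the affine functions. Then $[f]_\alpha\le C$.*

*Proof.* We have $\mathbb Ef^2\le1$, so $\|f\|_\alpha\lesssim1$. For $|S|\le2$, let $f_{-S}$ be $f$ with all terms that involve $S$ deleted. The deleted part has variance $O(1)$ by Lemma 3. By Lemma 1(a), its mean is at most $\sum_{i\in S}(\kappa v_i\sum_jv_jc_{ij}^2)^{1/2}\lesssim1$ in absolute value. Thus $\mathbb Ef_{-S}^2\lesssim1$, and Lemma 1(c) gives $|\mathbb E^Sf_{-S}|\lesssim1$.

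In the affine case, $f-\varphi$ is orthogonal to $y_i$. Hence $(1-\alpha_i)c_i=\mathbb E^i(\varphi-f_{-i})=O(1)$, as required.

In the quadratic case, let $\tilde\alpha=\mathbb E^iY$. Applying Lemma 1(a) and (c) to centered linear functions gives
$$\sum_{j\ne i}(\tilde\alpha_j-\alpha_j)^2/v_j\lesssim1.$$
Conditioning on $Y_i=1$ changes $b_j$ by $4(J(\tilde\alpha-\alpha))_j=O(1)$. So Lemma 1(b) gives $v(\tilde\alpha_j)\asymp v_j$ for $j\ne i$. By (2) and Lemma 3 for the conditional law, $\mathbb E^if_{-i}^2\lesssim1$.

Now $f=f_{-i}+\bar y_i\partial_if$, and $f-\varphi$ is orthogonal to the quadratic $y_i\partial_if$. Hence
$$(1-\alpha_i)\,\mathbb E^i(\partial_if)^2=\mathbb E^i[(\varphi-f_{-i})\partial_if],$$
so $\mathbb E^i(\partial_if)^2\lesssim1$. Lemma 3 for the conditional law yields $\sum_jv_jc_{ij}^2\lesssim1$. Then $c_i=\mathbb E^i\partial_if-\sum_jc_{ij}(\tilde\alpha_j-\alpha_j)=O(1)$.

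Finally, orthogonality to $y_iy_j$ gives $|\mathbb E^{\{i,j\}}f|\le1$. On $\{y_i=y_j=1\}$,
$$f=f_{-\{i,j\}}+(1-\alpha_i)(\partial_if)_{-j}+(1-\alpha_j)(\partial_jf)_{-i}+(1-\alpha_i)(1-\alpha_j)c_{ij}.$$
The first three terms do not depend on $y_i$ or $y_j$, and they have bounded $L^2(P)$ norms. By Lemma 1(c), their conditional means are bounded. Hence $|c_{ij}|\lesssim1$. ∎

**Lemma 5.** *Let $f$ be a quadratic with $\mathbb Ef=0$ and $[f]_\alpha\le1$. Then $\mathbb E|f|^{2m}\le(Cm^3)^{2m}$ for all integers $m\ge1$.*

*Proof.* We compare $f$ with the polynomial
$$\tilde f(y)=1+\sum_j|c_j|^2y_j+\sum_{i<j}|c_{ij}|^2y_iy_j .$$
Let $\mathbb E_0$ be expectation under the product law with marginals $\alpha$. For a set $T$ of coordinates, a *$T$-factor* is a function $g$ obtained from $\partial_Af$, with $A\subseteq T$ and $|A|\le2$, by fixing the coordinates in $T$ at arbitrary binary values. Its *degree* is $2-|A|$. Let $\tilde g$ be $\partial_A\tilde f$ with all coordinates in $T$ set to one.

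We claim the following, with $K=C_1m^2$ and $C_1$ large. If $g_1,\dots,g_n$ are $T$-factors of total degree $D$, with $n\le m$ and $|T|+D\le2m$, then
$$\mathbb E\prod_k|g_k|^2\le2^{n-1}K^D\,\mathbb E_0\prod_k\tilde g_k. \tag{16}$$
We argue by induction on $n+D$. For $n=1$ there are three cases.

- In degree zero, $|g|^2=\tilde g$.
- In degree one, with $A=\{i\}$, Cauchy–Schwarz and Lemma 1(a) give
$$\mathbb E|g|^2\le(1+|T|)\Big(|c_i|^2+\sum_{j\in T}|c_{ij}|^2\Big)+\kappa\sum_{j\notin T}\alpha_j|c_{ij}|^2\le K\,\mathbb E_0\tilde g.$$
- In degree two, $|g|\le|f|+\sum_{j\in T}|\partial_jf|+|T|^2$. So $\mathbb E|g|^2\le Cm^4\le K^2\,\mathbb E_0\tilde g$, because $\tilde g\ge1$.

For $n\ge2$, let $F=g_1\otimes\dots\otimes g_n$, so that $|F|=\prod_k|g_k|$. Let $\Pi=\mathbb E_0\prod_k\tilde g_k$. The functions $\tilde g_k$ are nonnegative and increasing. Cauchy–Schwarz, the induction hypothesis and Harris's inequality therefore give
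$$|\mathbb EF|^2\le\mathbb E|g_1|^2\ \mathbb E\prod_{k\ge2}|g_k|^2\le2^{n-2}K^D\,\Pi .$$

We bound the variance by Lemma 2. Only sets $S$ disjoint from $T$ contribute. The product rule is
$$\partial_jF=\sum_k\Big(\bigotimes_{l<k}g_l|_{y_j=1}\Big)\otimes\partial_jg_k\otimes\Big(\bigotimes_{l>k}g_l|_{y_j=0}\Big).$$
If $|S|=s$, it expresses $\partial_SF$ as a sum over the at most $m^s$ partitions of $S$ into labeled, possibly empty sets $B_1,\dots,B_n$. Each nonzero term is a product of $(T\cup S)$-factors of total degree $D-s$. Cauchy–Schwarz and the induction hypothesis give
$$\alpha^S\,\mathbb E|\partial_SF|^2\le m^s\,2^{n-1}K^{D-s}\sum_{(B_k)}\mathbb E_0\prod_kY^{B_k}\partial_{B_k}\tilde g_k .$$
The polynomial $y^B\partial_B\tilde g$ is the sum of those monomials of $\tilde g$ that contain $B$. When we also sum over $|S|=s$, each product of monomials in $\Pi$ is thus counted at most $\binom Ds\le(2m)^s/s!$ times. Hence
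$$\operatorname{Var}F\le2^{n-1}K^D\,\Pi\sum_{s\ge1}(2Cm^2/K)^s\le2^{n-2}K^D\,\Pi .$$
This proves (16).

For $|T|\le2m$, the bound $[f]_\alpha\le1$ gives $\mathbb E_0[Y^T\tilde f]\le Cm^2\,\mathbb E_0Y^T$. Expanding powers of $\tilde f$ into monomials, we obtain $\mathbb E_0\tilde f^m\le(Cm^2)^m$. The lemma follows from (16) with $T=\emptyset$ and $g_1=\dots=g_m=f$. ∎

For fixed $J$, the map from $h$ to the marginals is a diffeomorphism onto $(0,1)^M$, as in any minimal exponential family. Let $P[J,\alpha]$ denote the model with marginals $\alpha$. Let $\mathcal N$ be the set of all $P[J,\alpha]$ with
$$J\in\mathcal J,\qquad|\alpha_j-\hat\alpha_j|\le\hat v_j/2\ \text{ for all }j,\qquad\sum_j(\alpha_j-\hat\alpha_j)^2/\hat v_j\le1.$$
This set is convex in $(J,\alpha)$. By (2) and Lemma 3, its members satisfy $\operatorname{Var}f\asymp\|f\|_{\hat\alpha}^2$ and $[f]_\alpha\asymp[f]_{\hat\alpha}$. By Lemma 1(b), their parameters lie in $\Theta$.

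**Lemma 6.** *Let $P_0=P[J,\alpha]$ and $P_1=P[\tilde J,\tilde\alpha]$, with $J,\tilde J\in\mathcal J$.*

(a) *If $\tilde J=J$, then $\mathrm{TV}(P_0,P_1)\lesssim\|\tilde\alpha-\alpha\|_1$.*

(b) *Suppose $P_0,P_1\in\mathcal N$. Put $G=4\sum_{i<j}(\tilde J_{ij}-J_{ij})(y_i-\hat\alpha_i)(y_j-\hat\alpha_j)$ and $\delta^2=\|G\|_{\hat\alpha}^2+\sum_j(\tilde\alpha_j-\alpha_j)^2/\hat v_j$. Then*
$$\|\log(P_1/P_0)\|_{\hat\alpha}\lesssim\delta,\qquad|\mathbb E_{P_1}W-\mathbb E_{P_0}W|\lesssim\delta,\qquad\mathrm{KL}(P_0\|P_1)\lesssim\delta^2.$$
*If also $\tilde\alpha=\alpha$, then $\mathrm{KL}(P_0\|P_1)\gtrsim\delta^2$.*

*Proof.* Let $P_t$ interpolate linearly in $(J,\alpha)$, and let $s_t=\frac d{dt}\log P_t$. For every $F$, $\frac d{dt}\mathbb E_{P_t}F=\operatorname{Cov}_t(F,s_t)$. In particular, $\operatorname{Cov}_t(Y,s_t)=\tilde\alpha-\alpha$.

In (a), $s_t$ is affine. For $|\varphi|\le1$, we therefore have $\operatorname{Cov}_t(\varphi,s_t)=c'(\tilde\alpha-\alpha)$, where $c$ holds the slopes of the affine projection of $\varphi$. Lemma 4 gives $\|c\|_\infty\lesssim1$, and we integrate over $t$.

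In (b), $s_t$ equals $G+c_t'y$ plus a constant. Therefore
$$\|s_t\|_{\hat\alpha}^2\lesssim\operatorname{Var}_ts_t=c_t'(\tilde\alpha-\alpha)+\operatorname{Cov}_t(G,s_t)\lesssim\delta\|s_t\|_{\hat\alpha}.$$
Integrating $\|s_t\|_{\hat\alpha}\lesssim\delta$ gives the first bound. It also gives $|(\mathbb E_{P_1}-\mathbb E_{P_0})f|\lesssim\delta\|f\|_{\hat\alpha}$ for every real quadratic $f$, which is the second bound. Taking $f=\log(P_1/P_0)$ gives the third.

If $\tilde\alpha=\alpha$, linear functions have constant means along the path. Hence
$$\frac d{dt}\mathrm{KL}(P_0\|P_t)=(\mathbb E_{P_t}-\mathbb E_{P_0})G=\int_0^t\operatorname{Var}_u(s_u)\,du\gtrsim t\|G\|_{\hat\alpha}^2.\qquad∎$$

For the filter we need a standard bound. If $\mathrm{TV}(\mu,\nu)\le\delta\le1/2$, comparing each law with the normalization of $\min(\mu,\nu)$ by Cauchy–Schwarz gives
$$|\mathbb E_\mu F-\mathbb E_\nu F|\le\sqrt{2\delta}\,\big(\sqrt{\operatorname{Var}_\mu F}+\sqrt{\operatorname{Var}_\nu F}\big). \tag{17}$$

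**Lemma 7.** *Suppose that a batch differs in a fraction at most $\eta\le1/20$ from a sample with empirical law $\nu$. Suppose also that, whenever $\mathrm{TV}(w,\nu)\le2\eta$, the filter is applied only with functions satisfying $\operatorname{Var}_wF>100\operatorname{Var}_\nu F$. Then $\mathrm{TV}(w,\nu)\le2\eta$ throughout, and the filter stops within $N$ steps.*

*Proof.* We show by induction that no more weight has been removed from unchanged points than from changed points. This invariant leaves weight at least $1-2\eta$ on the unchanged points, so it implies $\mathrm{TV}(w,\nu)\le2\eta$. By (17), the unchanged points contribute at most
$$\operatorname{Var}_\nu F+|\mathbb E_wF-\mathbb E_\nu F|^2\le(0.01+5\eta)\operatorname{Var}_wF$$
to $\sum_iw_i\tau_i$. The whole sum is at least $(1-2\eta)\operatorname{Var}_wF$. So they contribute less than half, and the invariant is preserved. Each step sets at least one weight to zero. ∎

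## EC.2. Proof of Proposition 1

*Marginals.* Let $\alpha$ be the marginals of $P_{\theta_0}$. We couple the first batch with an i.i.d. sample from $P_{\theta_0}$, whose empirical law we call $\nu$. With high probability, the two differ in at most $2\epsilon N$ points, and all means and covariances under $\nu$ are correct to within $\epsilon/M^2$.

Suppose that $\mathrm{TV}(w,\nu)\le4\epsilon$ and $x\in[0,1]^M$. We claim that
$$\sum_jx_jv(\alpha_j)\lesssim\epsilon+\sum_jx_jv(a_j). \tag{18}$$
By relabeling, assume $\alpha_j\le1/2$. Then $a_j\le3/4$, so $a_j\le4v(a_j)$. The variable $x'Y$ is nonnegative, and $\operatorname{Var}_\nu(x'Y)\le\kappa x'\alpha+\epsilon$. Removing mass $4\epsilon$ from $\nu$ therefore leaves
$$x'a\ge(1-4\epsilon)x'\alpha-\epsilon-\sqrt{4\epsilon(\kappa x'\alpha+\epsilon)}\ge x'\alpha/2-C\epsilon ,$$
which proves (18).

By (18) and Lemma 1(a), any $X$ satisfying (4) meets the variance condition of Lemma 7. So $\mathrm{TV}(w,\nu)\le4\epsilon$ at termination.

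Let $d_j=v(a_j)+|a_j-\alpha_j|$ and $u_j=(a_j-\alpha_j)/d_j$. Then $|u_j|\le1$ and $d_j\ge v(\alpha_j)>0$. Put
$$\Delta=u'(a-\alpha)=\sum_ju_j^2d_j .$$
Since (4) fails for $X=uu'$, the variance of $u'Y$ is $O(\Delta+\epsilon)$ under $w$. By Lemma 1(a), the same holds under $\nu$. Then (17) gives $\Delta\lesssim\sqrt{\epsilon(\Delta+\epsilon)}$, so $\Delta\lesssim\epsilon$.

Define
$$\alpha^*_j=\hat\alpha_j+(\alpha_j-a_j)\,\mathbf 1\{|\alpha_j-a_j|\le v(a_j)/2\}.$$
Because $\hat v_j\ge v(a_j)$, we have
$$|\alpha_j^*-\hat\alpha_j|\le\hat v_j/2,\qquad\sum_j(\alpha_j^*-\hat\alpha_j)^2/\hat v_j\le\tfrac32\Delta,\qquad\|\alpha^*-\alpha\|_1\le\epsilon+3\Delta .$$
Set $P_{\theta_*}=P[J_0,\alpha^*]$. This model belongs to $\mathcal N$, and $\mathrm{TV}(P_{\theta_*},P_{\theta_0})\lesssim\epsilon$ by Lemma 6(a).

*Correlations.* Conditional on the first batch, we couple the second with an i.i.d. sample from $P_{\theta_*}$. With high probability, the two differ in a fraction $O(\epsilon)$ of the points. By Hoeffding's inequality, the mean and covariance of $W$ in the coupled sample are also correct to within $\epsilon$ in Euclidean and operator norm. Under $P_{\theta_*}$ we have $\operatorname{Cov}W\preceq CI$.

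Lemma 7 and (17) now give $|\mathbb E_wW-\mathbb E_{\theta_*}W|\lesssim\sqrt\epsilon$. The first-order coordinates of $\mathbb E_{\theta_*}W$ have norm $O(\sqrt\epsilon)$, so also
$$|\hat r-\mathbb E_{\theta_*}W|\lesssim\sqrt\epsilon.$$

*Likelihood.* We have $\nabla_h\ell(\theta)=2(\hat\alpha-\mathbb E_\theta Y)$. For each $J$, the unconstrained maximum over $h$ is therefore attained at $P[J,\hat\alpha]$, whose parameters lie in $\Theta$. The Hessian in $h$ has norm at most $M$. The tolerance in (5) thus gives $|\alpha^Q-\hat\alpha|^2\le\epsilon^3/M^2$. Since $\hat v_j\ge\epsilon/(2M)$, it follows that $Q\in\mathcal N$ and $\sum_j(\alpha^Q_j-\hat\alpha_j)^2/\hat v_j\le\epsilon$.

Let $P_{\tilde\theta}=P[J_0,\alpha^Q]$. Comparing it with $P_{\theta_*}$ in Lemma 6(b) gives $|\hat r-\mathbb E_{\tilde\theta}W|\lesssim\sqrt\epsilon$. Let $\delta$ be the distance of that lemma between $P_{\tilde\theta}$ and $Q$. These two models have the same marginals, so
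$$\delta^2\lesssim\mathrm{KL}(P_{\tilde\theta}\|Q)=\ell(\tilde\theta)-\ell(\hat\theta^{\rm PI})+\big(t(\tilde\theta)-t(\hat\theta^{\rm PI})\big)'(\mathbb E_{\tilde\theta}W-\hat r)\lesssim\epsilon+\delta\sqrt\epsilon .$$
Hence $\delta\lesssim\sqrt\epsilon$. The distance between $Q$ and $P_{\theta_*}$ is then also $O(\sqrt\epsilon)$, and Lemma 6(b) proves (7). The final claim is Pinsker's inequality. ∎

## EC.3. Computation of the Estimators

Under (3), the Glauber dynamics has relaxation time at most $\kappa M$. For $\theta\in\Theta$, we have $\max_y\log(1/P_\theta(y))\lesssim MB$. So $P_\theta$ can be sampled in polynomial time. Expectations of polynomially bounded functions can then be computed to inverse-polynomial accuracy, with exponentially small failure probability.

Such expectations give the gradients of $\Lambda$ and of $\mathrm{KL}(Q\|P_\theta)$. They also give every coefficient in the other terms of (6). The supremum over $\mathcal F_1$ maximizes a linear function under convex quadratic constraints. For $f\in\mathcal F$, we have
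$$|f|^2=(W-\mathbb E_QW)'X(W-\mathbb E_QW),$$
where $X\succeq0$ is the Gram matrix of the coefficients. The condition $[f]_{\hat\alpha}\le1$ consists of polynomially many linear constraints on the diagonal of $X$. So the supremum over $\mathcal F$ is a bounded semidefinite program.

Both (5) and (6) are convex programs whose Lipschitz constants and diameters are polynomial in $M/\epsilon$. The projected subgradient method with inverse-polynomial oracle errors reaches the stated tolerances in polynomially many steps.

The stopping tests of the two filters are a semidefinite program and an eigenvalue computation. Their thresholds are used only up to a factor of two, so approximate solutions suffice.

## EC.4. Proof of Theorem 2

We are given two circuits $\phi_1,\phi_2$, with the promise that exactly one is satisfiable, and we must decide which. A polynomial-time procedure that succeeds with probability $0.6$ implies $\mathrm{NP}=\mathrm{RP}$. Indeed, after amplification it finds a satisfying assignment of any satisfiable circuit by fixing one input at a time. When both restrictions are satisfiable, either answer will do.

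*Step 1: equations.* Build a NAND circuit with inputs $u_1,u_2\in\{0,1\}$, an assignment $a$, and $r\in\{0,1\}^{10}$. It accepts in exactly three cases:

- $u_1=u_2$, $a=0$ and $r=0$;
- $(u_1,u_2)=(1,0)$ and $\phi_1(a)=1$;
- $(u_1,u_2)=(0,1)$ and $\phi_2(a)=1$.

With one variable per wire, accepting computations are the solutions of quadratic equations over $\mathbb F_2$, each involving at most three variables. There are two known solutions $z^0$ and $z^1$, with $u=(0,0)$ and $u=(1,1)$. If $\phi_1$ is the satisfiable circuit, at least $2^{10}$ solutions have $u=(1,0)$ and none has $u=(0,1)$. The other case is symmetric.

*Step 2: encoding.* Split each variable into five additive shares over $\mathbb F_2$. For $k=1,2$, add two unsplit bits $t_{k1},t_{k2}$ and the equation $u_k=t_{k1}+t_{k2}$.

Give each equation a complete graph on 25 nodes $(i,j)\in\{1,\dots,5\}^2$, with one bit on each edge. Node $(i,j)$ *sees* its incident edge bits and shares $i$ and $j$ of the variables in that equation. In the equation for $u_k$, node $(1,1)$ also sees $t_{k1}$, and node $(2,2)$ also sees $t_{k2}$.

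Expand the equation in the shares, and assign each monomial to a node that sees it. A node's view is *valid* if the sum of its edge bits equals the sum of its monomials. Edge bits that make all views valid exist exactly when the equation holds, and their number is then always the same.

We use one spin for each share, each $t_{kl}$ and each edge bit. We also use one indicator spin for each valid view of each node. Let $d$ be the number of spins, which we may assume is large. Let $V$ be the sum of the following penalties:

- for each node, the square of (the number of its active indicators minus one);
- for each active indicator, the number of bits of its view that disagree with the corresponding spins.

Then $V$ is a nonnegative, integer-valued quadratic. Its zeros are exactly the encodings of solutions, and every solution has the same number $n_0$ of encodings. Let $\mathbb E_z$ denote the average over encodings of $z$.

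Let $\pi$ be uniform on the encodings of $z^0$ and $z^1$. We can sample from $\pi$ without knowing which circuit is satisfiable. Each $u_k=t_{k1}\oplus t_{k2}$ is a real quadratic in the spins. If $\phi_1$ is satisfiable, the quadratic
$$H=-2d\,(2V+u_1-u_2)$$
vanishes on the support of $\pi$ and is at most $-2d$ elsewhere. So $\pi$ is within $2^de^{-2d}$ of the law proportional to $e^H$. If $\phi_2$ is satisfiable, exchange $u_1$ and $u_2$.

*Step 3: decoding.* Every real quadratic $G$ in the spins satisfies
$$\mathbb E_zG=A+\beta_1u_1+\beta_2u_2\quad\text{for all solutions }z, \tag{19}$$
with constants $A,\beta_1,\beta_2$. To see this, note that two spins are determined by the views of at most two nodes. Given all shares, the edge bits in these views are uniform subject to the parity constraints of the two nodes, because the remaining nodes of each graph are connected. The two views contain at most four shares of each variable, and these shares are uniform. The joint law of the views can therefore depend on $z$ only if they contain both $t_{k1}$ and $t_{k2}$ for some $k$. In that case it depends only on $u_k$. This proves (19).

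A uniform encoding of $z$ is generated from independent uniform bits. These are four shares per variable, the bits $t_{k1}$, and the edge bits outside a spanning tree of each graph. Each spin depends on a bounded number of them. This has two consequences. First, $\beta_1$ and $\beta_2$ can be computed from the coefficients of $G$, one monomial at a time, by enumeration under $z^0$ and $z^1$. Second, under $\mathbb E_z$, the function $G$ is a polynomial in uniform bits of degree at most an absolute constant $D$.

Suppose that an Ising model $\hat\pi$ satisfies $\mathrm{TV}(\hat\pi,\pi)\le\delta_1:=9^{-D}/16$. Let $G=\log(2n_0\hat\pi)$. Then $\pi(|G|>1)\le4\delta_1$, so this event has probability at most $9^{-D}/2$ under each of $z^0$ and $z^1$.

Bonami's lemma states that $\mathbb E_zG^4\le9^D(\mathbb E_zG^2)^2$ (O'Donnell 2014, Chapter 9). By the Paley–Zygmund inequality, $G^2\ge\mathbb E_zG^2/4$ with probability at least $\frac9{16}9^{-D}$. Hence $\mathbb E_zG^2\le4$ for $z=z^0,z^1$, and so
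$$|A|\le2,\qquad|A+\beta_1+\beta_2|\le2.$$
If $\phi_1$ is satisfiable, Jensen's inequality and (19) show that the encodings with $u=(1,0)$ have $\hat\pi$-mass at least $2^9e^{A+\beta_1}$. Thus $A+\beta_1<-6$, which forces $A+\beta_2>2$. So $\beta_1<\beta_2$. By symmetry, the comparison of $\beta_1$ and $\beta_2$ identifies the satisfiable circuit. It does not require the normalizing constant of $\hat\pi$.

*Step 4: embedding near the threshold.* Write the spins as $s\in\{\pm1\}^d$, and write $H$ in multilinear form. Fix a rational $\beta\in(1,\gamma)$. Replace each spin by a block of odd size $n$ with the Curie–Weiss law proportional to $\exp(\beta n\bar x^2/2)$, where $\bar x$ is the block average. Let $\mu_+$ be this law conditioned on $\bar x>0$. It can be sampled by first drawing $\bar x$. A configuration of all blocks is uniquely $x_a=s_a\xi_a$ with $\bar\xi_a>0$, for $a=1,\dots,d$.

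We give the estimator samples from the law $P_{\rm obs}$ under which $s\sim\pi$ and $\xi\sim\mu_+^{\otimes d}$ are independent. We now check that this law satisfies (1) for a model in (8).

On $[0,1]$, the function $\beta t^2/2$ plus the binary entropy of $(1+t)/2$ has a unique maximizer $m_\beta\in(0,1)$, at which its second derivative is negative. The standard bounds on binomial coefficients therefore give
$$\mu_+(|\bar\xi-m_\beta|\ge t)\le C_\beta n^2e^{-c_\beta nt^2}. \tag{20}$$
Consider the Ising model
$$P_{\theta_0}(x)\propto\exp\Big(\sum_a\beta n\bar x_a^2/2+H(\bar x_1/m_\beta,\dots,\bar x_d/m_\beta)\Big).$$
The first term has eigenvalues in an interval of length $\beta$ and absolute row sums below $\beta$. The second adds row sums and fields of size $\mathrm{poly}(d)/n$. So (8) holds when $n$ is a sufficiently large polynomial in $d$.

The second term differs from $H(s)$ by at most $\Gamma=p(d)\sum_a|\bar\xi_a-m_\beta|$, for some polynomial $p$. By (20) with $t=n^{-1/3}$,
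$$\mathbb Ee^{\Gamma}\le\big(e^{p(d)n^{-1/3}}+C_\beta n^2e^{p(d)-c_\beta n^{1/3}}\big)^d=1+o(1)$$
when $n$ is a sufficiently large polynomial in $d$. With Step 2, this gives $\mathrm{TV}(P_{\rm obs},P_{\theta_0})=o(1)$. So (1) holds for large $d$.

*Step 5: conclusion.* With probability $2/3$, the estimator returns an Ising model $\hat P$ with $\mathrm{TV}(\hat P,P_{\rm obs})\le2\delta_0$. Draw a fresh $\xi\sim\mu_+^{\otimes d}$. The conditional law $\hat\pi_\xi=\hat P(s\mid\xi)$ is an Ising model in $s$, and its parameters are found by substituting $x_a=s_a\xi_a$. Moreover,
$$\mathbb E_\xi\,\mathrm{TV}(\hat\pi_\xi,\pi)\le2\,\mathrm{TV}(\hat P,P_{\rm obs})\le4\delta_0 .$$
Take $\delta_0=\delta_1/80$. By Markov's inequality, Step 3 applies to $\hat\pi_\xi$ with probability at least $0.95$. The procedure therefore identifies the satisfiable circuit with probability greater than $0.6$. ∎
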